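\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\cE{\mathcal E}\def\cM{\mathcal M}\def\cD{\mathcal D}
\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cY{\mathcal Y}
\def\bE{\mathbb E}\def\bP{\mathbb P}\def\C{\mathbb C}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\F{\mathbf F}\def\vv{\mathbf v}
\def\ep{\varepsilon}\def\vp{\varphi}\def\g{\gamma}\def\d{\partial}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\title{Strict convexity of conic Mabuchi's functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the equality case in the convexity of Mabuchi's functional. If the functional is affine along the weak geodesic joining two smooth K\"ahler metrics, then the geodesic is generated by a holomorphic vector field. The same holds for conic metrics with a one-sided Ricci bound, for all cone angles less than $2\pi$ along a simple normal crossing divisor.
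\end{abstract}

\maketitle

\section{Introduction}

Mabuchi's functional is convex along a smooth geodesic in the space of K\"ahler potentials, and it is affine only if the geodesic comes from a holomorphic vector field. Two K\"ahler potentials are joined by a $\mathcal C^{1,\bar1}$ geodesic \cite{Ch}, but in general not by a smooth one \cite{DL}. The convexity along these weak geodesics was proved by Berman--Berndtsson \cite{BB} and by Chen--Li--P\u aun \cite{CLP}.

Li \cite{L1} extended it to $\mathcal C^{1,\bar1}_\beta$ geodesics with cone singularities along a smooth semi-positive divisor. Much more is now known. Convexity holds along finite energy geodesics with klt twists \cite{BDL}, in big classes \cite{DNL,DTT}, and for weighted functionals with conic and cusp singularities \cite{X}.

The equality case has remained open, even without a divisor. For the Ding functional it was settled by Berndtsson \cite{Bo}. For Mabuchi's functional, Berman \cite{Be1} found a geodesic on $\mathbb P^1$, with one degenerate end point, along which the functional is affine although no vector field generates it. Li conjectured that this cannot happen between non-degenerate end points, and proved it when they are minimizers \cite{L2}. In \cite{L3} he proved it when $c_1(X)$ is zero or negative, under a stronger hypothesis on the $\ep$-geodesics.

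We prove the conjecture for all smooth end points, together with its conic version. Let $(X,\omega)$ be a compact connected K\"ahler manifold. Let $D=\sum D_j$ be a simple normal crossing divisor, possibly empty, with cone angles $2\pi\beta_j\in(0,2\pi)$.

\begin{theorem}\label{main}
Let $\omega_{\vp_0},\omega_{\vp_1}$ be conic K\"ahler metrics with $\mathcal C^{2,\alpha,\beta}$ potentials, each having Ricci curvature bounded below or bounded above on $X-D$. Let $\vp_t$ be the weak geodesic joining them. Then the conic Mabuchi functional $\cM_c(\vp_t)$ is convex and continuous on $[0,1]$, and exactly one of the following holds.
\begin{enumerate}
\item[(i)] $\cM_c(\vp_t)<(1-t)\cM_c(\vp_0)+t\cM_c(\vp_1)$ for all $0<t<1$.
\item[(ii)] There is a holomorphic vector field tangent to $D$, with flow $\Phi_\tau$, such that $\omega_{\vp_t}=(\Phi_{t+is})_*\omega_{\vp_0}$ for all $t\in[0,1]$ and $s\in\R$.
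\end{enumerate}
\end{theorem}

The convexity and the continuity are contained in \cite{BDL}; the dichotomy is new. When $D$ is empty, the end points are arbitrary smooth K\"ahler metrics. When $D$ is smooth, the hypothesis covers all $\mathcal C^{2,\alpha,\beta}$ metrics in the family $\mathcal R$ of \cite{L1}, where the conic cscK metrics of that paper lie. No regularity of the geodesic and no positivity of $D$ is assumed.

The difficulty is that $X$ may tear along the geodesic into pieces which move by different vector fields, as in Berman's example. In Section \ref{sec-3} we represent a geodesic with affine functional by a random holomorphic strip, along which the metric is flat. In Section \ref{sec-4} we compare nearby strips, and show that the divergence of the velocity is constant on each strip. The mean of this divergence measures the tearing at $t=0$, and minus the tearing at $t=1$. Hence both vanish.

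Several ideas are borrowed. The subharmonicity of the volume element along Monge--Amp\`ere leaves goes back to Bedford--Burns \cite{BeBu}, and was used in \cite{CT,BB}. The description of leaves by a totally real boundary problem is Donaldson's \cite{Do1}. Our regularization is a variant of those in \cite{Be2,CLP}, and we use it in the spirit of the almost splitting theorem \cite{CC}. Strong convergence of volume elements in the affine case appears in \cite{L3}.

Two questions are not answered here. We do not know whether the Ricci bound can be dropped when $D$ is non-empty. Also, (i) does not assert that the functional is non-affine on every proper subinterval.

\section{Conic metrics and energies}

We put $dd^c=i\d\bar\d$ and normalize $\int_X\omega^n=1$. We write $\tau=t+is$, $\Sigma=\{0<t<1\}$ and $\kappa=i\,d\tau\wedge d\bar\tau$. Constants $C,N$ may change from line to line.

\subsection{Tame potentials}
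As in \cite{L1}, a conic K\"ahler metric is smooth on $X-D$ and quasi-isometric to the model cone metric. For the spaces $\mathcal C^{2,\alpha,\beta}$ see \cite{Do2,GP}. We only use the following properties.

\begin{defn}
A bounded $\omega$-psh function $\vp$ is \emph{tame} if there is a proper analytic subset $Z\subset X$ such that:
\begin{enumerate}
\item[(T1)] $\vp$ is smooth on $X-Z$, $\omega_\vp\ge c\,\omega$ for some $c>0$, and $\omega_\vp^n=\rho\,\omega^n$ with $\rho\in L^p$ for some $p>1$;
\item[(T2)] for some $\alpha\in(0,1)$, the $C^{2,\alpha}$ norm of $\vp$ on $\{\dist(\cdot,Z)\ge r\}$ is $O(r^{-N})$;
\item[(T3)] $\log\rho$ is a difference of two quasi-psh functions.
\end{enumerate}
\end{defn}

The potentials in Theorem \ref{main} are tame with $Z=D$. Indeed (T1) is clear, and (T2) follows from the H\"older bound on the metric and the Schauder estimates. Let $s_j$ be the section defining $D_j$, and put $\phi_D=\sum(1-\beta_j)\log|s_j|^2$. By the Ricci bound, one of the bounded functions $C\vp\pm(\log\rho+\phi_D)$ is $C'\omega$-psh on $X-D$, hence on $X$. This gives (T3).

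\subsection{Energies}
For a closed smooth real $(1,1)$ form $\chi$, put
$$\cE(\vp)=\frac1{n+1}\sum_{j=0}^n\int_X\vp\,\omega_\vp^j\wedge\omega^{n-j},\qquad
\cE^\chi(\vp)=\sum_{j=0}^{n-1}\int_X\vp\,\chi\wedge\omega_\vp^j\wedge\omega^{n-1-j}.$$
Along a bounded subgeodesic with current $\mathcal G=\omega+dd^c\vp$ on $X\times\Sigma$, we have
\begin{equation}\label{hess}
dd^c\cE=\frac1{n+1}\int_X\mathcal G^{n+1},\qquad dd^c\cE^\chi=\int_X\chi\wedge\mathcal G^n .
\end{equation}
Thus $\cE$ is affine along geodesics. We omit its multiple from Mabuchi's functional, and write
$$\cM(\vp)=\int_X\rho\log\rho\;\omega^n-\cE^{\Ric\omega}(\vp).$$
By \cite[Theorem 4.7]{BDL}, $\cM$ is convex and continuous along a finite energy geodesic whose end points have finite entropy.

Write $dd^c\phi_D=2\pi\sum(1-\beta_j)[D_j]-\theta_D$. The conic functional is
$$\cM_c(\vp)=\int_X(\log\rho+\phi_D)\,\omega_\vp^n-\cE^{\Ric\omega-\theta_D}(\vp)+c\,\cE(\vp),$$
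with $c$ chosen so that $\cM_c(\vp+1)=\cM_c(\vp)$. Our task is to prove the following.

\begin{theorem}\label{tame}
Suppose $\vp_0,\vp_1$ are tame and $\cM(\vp_t)$ is affine on $[0,1]$. Then there is a holomorphic vector field on $X$ whose flow satisfies $\omega_{\vp_t}=(\Phi_{t+is})_*\omega_{\vp_0}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Integration by parts gives, up to a constant,
$$\cM_c=\cM+c\,\cE+2\pi\sum_j(1-\beta_j)\sum_{k=0}^{n-1}\int_{D_j}\vp\,\omega_\vp^k\wedge\omega^{n-1-k}.$$
The last sum is convex and continuous along $\vp_t$, by (\ref{hess}) on each $D_j$. Hence so is $\cM_c$. If (i) fails, then $\cM_c$ is affine, and therefore $\cM$ is affine. Theorem \ref{tame} gives a vector field. It is tangent to $D$, because $\Phi_{is}$ preserves the singular set of $\omega_{\vp_0}$.

Conversely, it is classical that $\Phi_t$ changes $\cM_c$ by $t$ times a constant, the log Futaki invariant. So (ii) excludes (i).
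\end{proof}

\subsection{Derivatives of the geodesic}
From now on the hypotheses of Theorem \ref{tame} are in force, with one set $Z$ for both ends. Write $\omega_t=\omega_{\vp_t}$ and $\mu_t=\omega_t^n=\rho_t\,\omega^n$. We have $|\vp_t-\vp_{t'}|\le C|t-t'|$. Integration by parts then shows that
\begin{equation}\label{lip}
\cE^\chi(\vp_t)\ \text{ and }\ \int_X\psi\,d\mu_t\ \text{ are Lipschitz in }t,
\end{equation}
for every quasi-psh function $\psi$.

Fix a finite atlas with local potentials of $\omega$, and let $u_t$ be the resulting local potential of $\omega_t$. By Lemma \ref{CZ}, at almost every point $u_t$ has a Taylor expansion in the mean,
$$u_t(x)+2\re(\eta\cdot\xi)+\re B(\xi,\xi)+G(\xi,\bar\xi).$$
Here $G$ is the absolutely continuous part of $\omega_t$, and $\det G=\rho_t\det\omega$ almost everywhere. The last identity follows from \cite{GLZ}: for bounded psh $u$, one has $(dd^cu)^n\ge f\,dV$ if and only if $\Delta_Hu\ge f^{1/n}$ for all normalized constant coefficient Laplacians $\Delta_H$.

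Let $\mathcal N_t\ge1$ be the maximal function of Lemma \ref{CZ} for $u_t$. It is bounded in weak $L^1$, uniformly in $t$, and it dominates $|\eta|,|B|,|G|$ up to a constant.

By the theorems of Egorov and Lusin, there are compact sets $\cY\subset(0,1)\times X$, of $\mu_t\,dt$-measure as close to $1$ as we wish, on which $\eta,B,G$ are continuous, $G>0$, and the expansion is uniform. Comparing the expansions at two points of $\cY$, we get uniformly
\begin{equation}\label{whitney}
\eta_t(x+\xi)-\eta_t(x)=B\xi+G\bar\xi+o(|\xi|),\qquad (t,x),\ (t,x+\xi)\in\cY .
\end{equation}

\begin{lemma}\label{UI}
\begin{enumerate}
\item[(a)] The maps $t\mapsto\rho_t$ and $t\mapsto\rho_t\log\rho_t$ are continuous from $[0,1]$ to $L^1$.
\item[(b)] The functions $\log\rho_t$, $\log\mathcal N_t$, and any fixed quasi-psh function, are uniformly integrable with respect to the measures $\mu_t$.
\item[(c)] As $t\to i\in\{0,1\}$, the data $(\eta,B,G)$ of $u_t$ converge in measure to those of $u_i$.
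\end{enumerate}
\end{lemma}
\begin{proof}
The measures $\mu_t$ are weakly continuous and their entropy is continuous. So (a) follows from the strict convexity of $x\log x$ and Scheff\'e's lemma. Part (b) follows from (a) and the inequality $\rho\log y\le4\rho\log^+\rho+y^{1/4}\log y$, valid for $y\ge1$.

For (c), the measure $\omega_t\wedge\omega_i^{n-1}$ has mass $1$ and dominates $(\rho_t/\rho_i)^{1/n}\mu_i$, whose mass tends to $1$. Thus the arithmetic-geometric mean inequality is asymptotically an equality. It follows that $\omega_t\to\omega_i$ in total variation, locally on $X-Z$. Now apply Lemma \ref{CZ} to $u_t-u_i$.
\end{proof}

\section{Leaves of the geodesic}\label{sec-3}

\begin{prop}\label{leaves}
There is a probability measure $\bP$ on the holomorphic maps $\g:\Sigma\to X$, invariant under translation in $s$, such that:
\begin{enumerate}
\item[(a)] $\g(t+is)$ has law $\mu_t$;
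\item[(b)] $\bE\,\g^*\chi=dd^c\cE^\chi(\vp_t)$ for every closed smooth real $(1,1)$ form $\chi$;
\item[(c)] almost surely, $u_t(\g(\tau))$ is harmonic in $\tau$.
\end{enumerate}
\end{prop}

We call these maps \emph{leaves}. The proof occupies the next three subsections.

\subsection{Regularization}
Approximate $\rho_i$ in $L^p$ by smooth positive densities $e^{f_i^k}$ of mass one. By Yau's theorem and Ko\l odziej's stability theorem \cite{Ko}, the corresponding K\"ahler potentials $\vp_i^k$ converge uniformly to $\vp_i$. Hence $\cM(\vp_i^k)\to\cM(\vp_i)$.

Choose $\ep=\ep_k\to0$ so fast that $\ep\|f_i^k\|_{C^2}\to0$ and that $\vp_i^k-\ep f_i^k$ are K\"ahler potentials for $\theta=\omega+\ep\Ric\omega$. By \cite{Ch}, these two potentials are joined by a smooth $s$-invariant $\theta$-subgeodesic $w$ lying within $\ep^2$ of the $\theta$-geodesic. Then $w\to\vp$ uniformly. We usually suppress the index $k$.

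On $X\times(\bar\Sigma/i\Z)$ we solve
\begin{equation}\label{MA}
(\omega+\ep\kappa+dd^cv)^{n+1}=(n+1)\ep\,e^{(v-w)/\ep}\,\omega^n\wedge\kappa,\qquad v|_{t=i}=\vp_i^k .
\end{equation}
For large $C$, the function $(1-t)\vp_0^k+t\vp_1^k-Ct(1-t)$ is a subsolution. The right side increases with $v$, so Guan's theorem \cite{Gu}, \cite[Theorem 12]{PSS} gives a unique smooth solution. It is $s$-invariant.

Consider the K\"ahler metric $g=\ep^{-1}(\omega+dd^cv)+\kappa$ on $X\times\Sigma$, and let $\Delta=\tr_gdd^c$. Its volume form is a constant multiple of $\nu=e^{(v-w)/\ep}\omega^n\,dt\,ds$. Equation (\ref{MA}) gives
\begin{equation}\label{ric}
\Ric g\ge-g+\kappa,\qquad q:=|d\tau|_g^2=\frac{\omega_{v_t}^n}{e^{(v-w)/\ep}\omega^n}.
\end{equation}

\subsection{A priori estimates}
Let $\pr$ be the projection to $X$, and put
$$\cD=(1-q)+|\nabla d\tau|^2+|d\pr\wedge d\tau|^2 .$$

\begin{lemma}\label{apriori}
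We have $q\le1$ and $\tr_g\omega\le C\,(t(1-t))^{-2}$, and $v\to\vp$ uniformly. Moreover $\int\cD\,d\nu\to0$ over compact subsets of $X\times\Sigma$.
\end{lemma}
\begin{proof}
Bochner's formula and (\ref{ric}) give
\begin{equation}\label{boch}
\Delta q\ge|\nabla d\tau|^2-q(1-q).
\end{equation}
Since $q=1$ on the boundary, $q\le1$. Equivalently $\kappa\le g$, so $v$ is an $\omega$-subgeodesic, and $v\le\vp+o(1)$.

At a minimum of $v_t-(1-\sqrt\ep)w_t$ on $X$ we have $\omega_{v_t}\ge\frac12\sqrt\ep\,\omega$. As $q\le1$, we get $v-w\ge n\ep\log(\sqrt\ep/2)$ at that point. Hence $v\ge w-o(1)$ everywhere, and $v\to\vp$.

Put $e=\tr_g\omega$. The Chern--Lu inequality gives $\Delta\log e\ge-1-Ce$, while $\Delta v=\ep(n+1-q)-e$. For large $A$ it follows that
$$\Delta\big(\log e-Av+2\log(t(1-t))\big)\ge e-C(t(1-t))^{-2}.$$
The maximum principle gives the bound on $e$.

Let $\cE_\theta$ be the energy $\cE$ with reference form $\theta$. Expanding in $\ep$, we have $\cE_\theta(w_t)=\cE(w_t)+\ep\,\cE^{\Ric\omega}(w_t)+O(\ep^2)$. Put
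$$m_k(t)=\ep^{-1}\big(\cE(v_t)-\cE_\theta(w_t)\big).$$
By our choice of boundary values and of $\ep$, $m_k(i)\to\cM(\vp_i)$ for $i=0,1$.

The difference $\cE(v_t)-\cE(w_t)-\int(v_t-w_t)\omega_{v_t}^n$ is a positive combination of the integrals
$$\int_X i\d(v_t-w_t)\wedge\bar\d(v_t-w_t)\wedge\omega_{v_t}^j\wedge\omega_{w_t}^{n-1-j}.$$
Since $\omega_{w_t}=\theta_{w_t}-\ep\Ric\omega$ with $\theta_{w_t}\ge0$, it is at least $-C\ep\|v-w\|_\infty$. Also $(v-w)/\ep\ge\log(\omega_{v_t}^n/\omega^n)$, because $q\le1$. The lower semi-continuity of entropy now gives $\liminf m_k(t)\ge\cM(\vp_t)$.

By (\ref{hess}) and (\ref{MA}), $m_k$ is within $O(\ep)$ of a convex function with second derivative $4\int_X(1-q)e^{(v-w)/\ep}\omega^n$. Since $\cM(\vp_t)$ is affine, these convex functions converge to it. Their second derivatives therefore tend to zero locally in $L^1$, that is, $\int(1-q)\,d\nu\to0$ locally.

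Integrating (\ref{boch}) against a cut-off function of $t$ gives $\int|\nabla d\tau|^2d\nu\to0$ locally. Finally, $|d\pr\wedge d\tau|^2\nu$ is a constant times $\ep\,\omega\wedge\omega_{v_t}^{n-1}\wedge\kappa$, which has local mass $O(\ep)$.
\end{proof}

\subsection{Approximation by holomorphic discs}
Fix a small constant $c_0$, and put $r(\tau)=c_0t(1-t)$. By Lemma \ref{apriori}, the $g$-ball $B(y,4r(\tau(y)))$ is relatively compact in $X\times\Sigma$, and projects into a chart of $X$.

\begin{lemma}\label{disc}
Suppose $\tau(y_k)\to\tau_0\in\Sigma$, and the mean of $\cD$ over the ball $B(y_k,r(\tau(y_k)))$ tends to zero. Then, along a subsequence, there is a holomorphic map $\g$ from $\{|\tau-\tau_0|<c_1r(\tau_0)\}$ to a chart of $X$ such that
$$\pr-\g\circ\tau\to0\quad\text{in $C^1$ on }B(y_k,c_2r(\tau_0)).$$
The constants $c_1\gg c_2>0$ are uniform.
\end{lemma}
\begin{proof}
Rescale $g$ and $\tau$ so that the ball becomes a unit ball $B_1$ and $\tau(y_k)=0$. Since $\Ric g\ge-g$, we have uniform volume doubling, Poincar\'e and mean value inequalities. For bounded harmonic functions we also have the Cheng--Yau gradient estimate, and an interior mean square bound on the Hessian; see \cite{PL}.

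Call a sequence \emph{small} if it tends to zero in mean square on smaller concentric balls. Call a uniformly bounded sequence of harmonic functions $F$ \emph{horizontal} if $dF\wedge d\tau$ is small. The coordinates of $\pr$ are horizontal.

We claim that if $F$ is horizontal, then on any smaller ball there is a horizontal $F_1$ such that $|F_1|\le3\sup|dF|$ and $dF-F_1d\tau$ is small.

Let $b$ be the complex vector field with $bF=\langle dF,d\tau\rangle$. Then $dF-(bF)d\tau$ is small. The field $b$ is divergence free, and $\nabla b$ is small. Since $F$ is harmonic, for compactly supported $\phi$ we have
$$\Big|\int\langle\nabla(bF),\nabla\phi\rangle\Big|\le C\int|\nabla b|\,|\nabla F|\,|\nabla\phi| .$$
Thus the harmonic replacement $F_1$ of $bF$, adjusted by a constant, has $F_1-bF$ small, and it satisfies the stated bound. The form $\vartheta=dF-F_1d\tau$ is small, and $d\vartheta=-dF_1\wedge d\tau$. For a cut-off function $\phi$,
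$$\int\phi^2|dF_1\wedge d\tau|^2=-\int\langle\vartheta,d^*(\phi^2dF_1\wedge d\tau)\rangle .$$
The right side tends to zero in the mean, by the Hessian bound for $F_1$. This proves the claim.

Starting from a coordinate $F_0$ of $\pr$, we obtain $F_j$ with $dF_j-F_{j+1}d\tau$ small. These relations determine $F_j$ up to a small harmonic function. Performing $j$ steps which each reduce the radius by $1/(2j)$, we therefore get $|F_j|\le(Cj)^j$ on $B_{1/3}$, for $k$ large. Put
$$T_N(y,\lambda)=\sum_{j\le N}F_j(y)\frac{(\lambda-\tau(y))^j}{j!}.$$
Up to a small term, $d_yT_N=F_{N+1}(\lambda-\tau)^Nd\tau/N!$. On a ball $B_c$ and a disc $|\lambda|\le c'$ of uniform radii $c\ll c'$, this is at most $C2^{-N}$, and $|T_N|\le C$.

Let $\bar T_N(\lambda)$ be the mean of $T_N$ over $B_c$. Note that $T_N(y,\tau(y))=F_0(y)$. By the Poincar\'e inequality and Cauchy's formula in $\lambda$, the $L^2$ mean of $F_0-\bar T_N\circ\tau$ on $B_c$ is at most $C2^{-N}+o(1)$. Let $k\to\infty$ and then $N\to\infty$, and use Montel's theorem. We get a holomorphic function $\g$ with $F_0-\g\circ\tau$ small. This difference is harmonic, so it tends to zero in $C^1$ on $B_{c/2}$.
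\end{proof}

The map $\g$ is determined by the convergence on any ball of fixed radius inside $B(y_k,c_2r(\tau_0))$. Indeed, the image of such a ball under $\tau$ is connected. Its diameter stays away from zero, by the gradient estimate and the fact that $q\to1$ in the mean.

\begin{proof}[Proof of Proposition \ref{leaves}]
Let $\mathcal S$ be the space of pairs $(\tau_0,\g)$, where $\g$ maps $\{|\tau-\tau_0|<c_1r(\tau_0)/2\}$ holomorphically to $X$ and $|\g'|\le C/r(\tau_0)$. The projection $\mathcal S\to\Sigma$ is proper.

For each $k$ and $y$, choose measurably $(\tau(y),\g_y)\in\mathcal S$ minimizing, up to $1/k$, the uniform distance between $\pr$ and $\g_y\circ\tau$ on $B(y,c_2r(\tau(y))/2)$. By Lemma \ref{apriori}, Fubini's theorem and doubling, the mean of $\cD$ over $B(y,r(\tau(y)))$ tends to zero locally in $\nu$-measure. By Lemma \ref{disc}, so does the distance just minimized, and so does $d\pr-\g_y'\,d\tau$ at $y$. Let $\mathbf m$ be a weak limit of the images of $\nu$ in $\mathcal S$.

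For small $\lambda\in\C$, normalize the gradient of the harmonic function $\re(\bar\lambda\tau)$ so that it moves $\tau$ with velocity $q\lambda$. Its flow preserves $\nu$. In unit time it moves $y$ a distance at most $C|\lambda|$, to a point $y'$, and $\tau(y')-\tau(y)\to\lambda$ in measure. By the uniqueness just noted, $\g_y$ and $\g_{y'}$ agree in the limit.

Hence $\mathbf m$ is locally invariant under the operation which moves the centre $\tau_0$ by $\lambda$ and keeps the map. Every germ in the support of $\mathbf m$ therefore continues along all paths in $\Sigma$. By the monodromy theorem it extends to $\Sigma$, with $|\g'|\le C/r(\tau)$. The invariance then says that $\mathbf m=dt\,ds\otimes\bP$, for a measure $\bP$ on this compact space of maps.

We have $q\nu=\omega_{v_t}^n\,dt\,ds\to\mu_t\,dt\,ds$, which gives (a). Next, $\tr_g\chi$ is locally bounded, and it differs from $q\,\chi(\g_y',\bar\g_y')$ by a term tending to zero in measure. Also $(\tr_g\chi)\,\nu=\frac12\chi\wedge(\ep g)^n$, which converges to $\frac12\chi\wedge\mathcal G^n$. With (\ref{hess}) this gives (b). Averaging over translations in $s$ and passing to a limit makes $\bP$ invariant.

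Finally, the positive measure $\g^*\omega+dd^c(\vp_t(\g(\tau)))$ has expectation
$$dd^c\Big(\cE^\omega(\vp_t)+\int_X\vp_t\,d\mu_t\Big)=(n+1)\,dd^c\cE(\vp_t)=0.$$
This proves (c).
\end{proof}

\subsection{Interior flatness}
By (a), for almost every leaf the data $\eta,B,G$ at $(t,\g(\tau))$ are defined for almost every $\tau$. We regard them as functions of $\tau$.

\begin{prop}\label{flat}
For almost every leaf, $\eta$ and $B$ agree almost everywhere with holomorphic functions, and $\g^*TX$ has a holomorphic frame $E$ which is unitary for $G$. Moreover
\begin{equation}\label{eta}
\eta'=B\g'-G\bar\g',
\end{equation}
and $E^{-1}\g'$ is constant.
\end{prop}
\begin{proof}
In a chart, the function $u_t(\g(\tau)+\xi)-u_t(\g(\tau))$ is psh in $(\tau,\xi)$, by (c). The function $\log\mathcal N_t(\g(\tau))$ is locally integrable, by Lemma \ref{UI}. Lemma \ref{blow} with $d=1$ shows that $\re(\eta\cdot\xi)$ is psh. Since it is odd in $\xi$, $\eta$ is holomorphic.

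Subtract $2\re(\eta\cdot\xi)$, and apply Lemma \ref{blow} with $d=2$. We find that $G(\xi,\bar\xi)+\re B(\xi,\xi)$ is psh. Averaging under $\xi\mapsto i\xi$, so is $G(\xi,\bar\xi)$. By Lemma \ref{det}, $\log\det G$ is subharmonic. In other words,
$$dd^c\big(\log\rho_t(\g(\tau))\big)-\g^*\Ric\omega\ge0 .$$
The expectation of the left side is $dd^c\cM(\vp_t)=0$. So $\log\det G$ is harmonic, and Lemma \ref{det} gives $E$.

In this frame, $|e|^2+\re B(Ee,Ee)$ is psh. Replacing $e$ by $ie$ shows that the $\tau\bar\tau$ entry of its Levi form vanishes. The mixed entries must then vanish too, so $B$ is holomorphic.

Apply (\ref{whitney}) to the points $\g(t+is)$ and $\g(t+is')$, at a density point $s$ of the set where $(t,\g(t+is))\in\cY$. This gives (\ref{eta}). Thus $G(\g',\bar\g')=\g'\cdot(B\g'-\eta')$ is both holomorphic and real, hence constant. The holomorphic vector $E^{-1}\g'$ has constant norm, so it is constant.
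\end{proof}

The pairs $(x,\eta)$ form a holomorphic affine bundle $W\to X$, modelled on $T^*X$. The triples $(x,\eta,B)$ form a holomorphic affine bundle $\cJ\to X$, modelled on the bundle of holomorphic $2$-jets of functions vanishing at $x$. A leaf thus has holomorphic lifts $\tilde\g:\Sigma\to W$ and $\hat\g:\Sigma\to\cJ$.

\subsection{Regularity at the boundary}
By (b) and (\ref{lip}), $\bE\int_0^1|\g'(t)|^2dt<\infty$. So the limits $\g(0)$ and $\g(1)$ exist almost surely, with laws $\mu_0$ and $\mu_1$.

By Lemma \ref{UI} and Lusin's theorem, the values of $\eta,B,G$ at $\g(t)$ converge in probability, as $t\to i$, to those of $u_i$ at $\g(i)$. Any fixed measurable function on $X$ converges along $\g$ in the same sense. Limits in $t$ are taken along the set of full measure where the identifications of Proposition \ref{flat} hold almost surely.

We use the following maximum principle. Suppose a random subharmonic function $\psi$ on $\Sigma$ is stationary in $s$, and $\psi(t)$ converges in $L^1(\bP)$ at both ends. Then $\psi$ lies below the Poisson integral $\psi^*$ of its boundary values. Indeed, $\bE(\psi-\psi^*)^+$ is a convex function of $t$ which tends to zero at both ends.

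Put $\Sigma_L=\bar\Sigma\cap\{|s|\le L\}$.

\begin{prop}\label{bdry}
For almost every leaf, $\hat\g$ and $E^{\pm1}$ extend smoothly to $\bar\Sigma$. The boundary curves avoid $Z$, and on $t=i$ the data $\eta,B,G$ are those of $u_i$. There is $N$, independent of $\g$, such that for all large $L$ the following are at most $L^N$:
\begin{enumerate}
\item[(i)] $|\g'|,|\eta|,|B|,|E^{\pm1}|$ on $\Sigma_L$;
\item[(ii)] $1/\dist(\g,Z)$ and the $C^\alpha$ norm of $E$, on $\d\Sigma\cap\Sigma_L$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\sigma$ be a holomorphic section along $\g$ of a fixed Hermitian holomorphic vector bundle on $X$. By (c), $\log(1+|\sigma|^2)-A\vp_t(\g)$ is subharmonic for large $A$. We apply this to $E$, to $E^{-1}$, and to $\hat\g$, viewing $\cJ$ as an affine hyperplane in a vector bundle.

By Lemma \ref{UI}(b), the maximum principle applies in each case. So $\log(1+|\sigma|^2)$ is bounded by a constant plus the Poisson integral of its boundary values. For $\sigma=E$ these values are bounded, by (T1). Hence $|\g'|_\omega\le C|\g'|_G$. The right side is constant on each leaf, so $\g$ is Lipschitz.

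Let $\psi_Z\le0$ be quasi-psh with logarithmic poles along $Z$, and put $\Theta=e^{-\delta\psi_Z}$. For small $\delta$ we have $\int(\Theta+|\nabla\Theta|_{\omega_i})\,d\mu_i<\infty$. This follows from $\rho_i\in L^p$ and the finiteness of $\int e^{\delta\psi_Z}\,i\d\psi_Z\wedge\bar\d\psi_Z\wedge\omega_i^{n-1}$.

On the invariant event $\{|\g'|_G\le R\}$, the boundary curves have speed at most $CR$ for $\omega_i$. So on this event, the supremum of $\Theta(\g)$ over a boundary segment of length one has finite expectation. The Borel--Cantelli lemma gives the bound on $1/\dist(\g,Z)$. Then (T2) and the Poisson bounds give (i).

Recall that a positive Hermitian matrix function of class $C^{k,\alpha}$ on a circle can be written as $M^*M$, with $M$ holomorphic, invertible and $C^{k,\alpha}$ on the closed disc \cite{Le}. Apply this to $\omega_i\circ\g$ near a boundary point. Then $ME$ and its inverse are bounded, with unitary boundary values, so $ME$ extends by reflection. Thus $E$ is $C^\alpha$.

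Since $E^{-1}\g'$ is constant, $\g$ is $C^{1,\alpha}$, and iteration shows that $E$ and $\g$ are smooth. The functions $\eta,B$ are locally bounded and holomorphic with smooth boundary values, so they are smooth too.

Finally, on half discs of radius $L^{-N'}$ with $N'$ large, (T2) makes the rescaled matrix $\omega_i\circ\g$ close to the identity in $C^\alpha$, after a constant change of frame. The same factorization and Cauchy's estimate then give the bound on $E$ in (ii).
\end{proof}

\section{Strict convexity}\label{sec-4}

Identify $\C^n$ with $\R^{2n}$. Along a leaf consider the real linear map
$$e\longmapsto\big(Ee,\;BEe+G\,\overline{Ee}\big)\in T_{\tilde\g(\tau)}W .$$
It is holomorphic in $\tau$, because $G\bar E=(E^T)^{-1}$. Its complex linear extension $\F(\tau):\C^{2n}\to T_{\tilde\g(\tau)}W$ is a holomorphic frame. On $t=i$, the space $\F(\R^{2n})$ is tangent to the graph $\Lambda_i\subset W$ of $\d u_i$.

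\subsection{Nearby leaves}
By Proposition \ref{bdry}, the ergodic theorem and Lusin's theorem, almost all leaves are covered by countably many sets $\cK$, which we call \emph{blocks}, with the following properties.
\begin{itemize}
\item The lifts $\hat\g$, $\g\in\cK$, form a compact set in $C^\infty(\bar\Sigma,\cJ)$, and the points $\g(0)$ lie in one coordinate ball.
\item There are a number $L_0$ and a set $\cY$ as in (\ref{whitney}) such that, for all $\g\in\cK$ and $L\ge L_0$, the bounds of Proposition \ref{bdry} hold, and $\{\tau\in\Sigma_L:(t,\g(\tau))\notin\cY\}$ has area at most $L/400$.
\end{itemize}

\begin{lemma}\label{near}
Given $A$, there is $A'>1$ with the following property. Put $r_L=\exp(-L^{A'})$. Let $\cK'$ be a measurable subset of a block, and let $\mathcal C\subset\C^n$ be an open cone. For almost every $\g\in\cK'$ and all large integers $L$, there is $\g_L\in\cK'$ such that $\dist(\tilde\g_L,\tilde\g)\le L^{-A}$ on $\Sigma_L$, and
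$$\xi_L:=\g_L(0)-\g(0)\in\mathcal C,\qquad r_L^2\le|\xi_L|\le r_L .$$
\end{lemma}
\begin{proof}
By (\ref{eta}), the maps $\tilde\g$ are bounded and Lipschitz on $\Sigma_L$, with constants polynomial in $L$. So $\cK'$ splits into at most $\exp(L^{A''})$ classes of diameter $L^{-A}$. Take $A'=A''+1$, and divide the chart into cubes of diameter $r_L$.

Fix a class and a cube, and consider the points $\g(0)$ of those leaves for which no $\g_L$ exists. The closure of this set meets each line parallel to a fixed vector of $\mathcal C$ in a set of diameter at most $r_L^2$. So it fills a fraction at most $Cr_L$ of the cube.

The bad starting points thus have total volume at most $Cr_L\exp(L^{A''})$. Since $\rho_0\in L^p$, the corresponding probabilities are summable in $L$.
\end{proof}

\begin{prop}\label{rigid}
If $A$ is large enough, then in local coordinates on $W$, and locally uniformly on $\bar\Sigma$,
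$$\tilde\g_L-\tilde\g=\F(\tau)\big(E(0)^{-1}\xi_L\big)+o(|\xi_L|).$$
\end{prop}
\begin{proof}
Let $z_j=(x,\eta)$ be the charts of $W$, and let $\phi_j$ be a partition of unity on $X$. On $\Sigma_L$ put
$$\zeta=\F^{-1}\sum_j\phi_j(\g)\,(dz_j)^{-1}\big(z_j(\tilde\g_L)-z_j(\tilde\g)\big)\in\C^{2n}.$$
The vectors being averaged are holomorphic in $\tau$, and they agree up to quadratic terms. On the boundary both lifts lie in $\Lambda_i$. By Proposition \ref{bdry} and (T2), with $N$ independent of $A$,
$$|\zeta|\le L^{N-A},\qquad|\bar\d\zeta|\le L^N|\zeta|^2,\qquad|\im\zeta|\le L^N|\zeta|^{1+\alpha}\ \text{ on }\d\Sigma .$$
Also $\zeta$ has $C^\alpha$ norm at most $L^N$ on $\d\Sigma$. By (\ref{whitney}), $|\im\zeta|=o(|\zeta|)$ uniformly on the set where both leaves lie in $\cY$, up to a null set. The complement of this set has area at most $L/200$.

We now make $\zeta$ holomorphic, by the similarity principle. On the boundary define the real matrix $S=(\im\zeta)(\re\zeta)^T/|\re\zeta|^2$, with $S=0$ where $\zeta=0$. Then $\zeta=(I+iS)\re\zeta$ there. If $m$ is the larger value of $|\zeta|$ at two points $s,s'$ of one boundary line, then
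$$|S(s)-S(s')|\le CL^N\min\big(m^\alpha,|s-s'|^\alpha/m\big)\le CL^Nm^{\alpha/2}|s-s'|^{\alpha'},$$
where $\alpha'=\alpha^2/4$. For large $A$, we can therefore extend $S$ to $\Sigma_L$ with $|S|\le L^{-3}$ and $|\nabla S|\le L^{-3}(t(1-t))^{\alpha'-1}$.

The map $\zeta^\circ=(I+iS)^{-1}\zeta$ is real on the boundary. Reflect it to the cylinder $\{|s|\le L\}\subset\C/2\Z$. It satisfies $\d_{\bar\tau}\zeta^\circ=\Upsilon\zeta^\circ$, for a matrix function with $|\Upsilon|\le CL^{-3}\dist(t,\Z)^{\alpha'-1}$.

Let $T$ be convolution with $\frac12\cot(\pi\tau/2)$, a fundamental solution of $\d_{\bar\tau}$ on the cylinder. The operator $\Pi\mapsto T(\Pi\Upsilon)$ has norm $O(L^{-2})$ on continuous matrix functions. So we can solve $\Pi=I-T(\Pi\Upsilon)$, with $\Pi=I+o(1)$. Then $\Pi\zeta^\circ$ is holomorphic.

This map satisfies the hypotheses of Lemma \ref{cyl}, since $|\zeta(0)|\ge cr_L^2$. Hence $\zeta=\zeta(0)+o(|\zeta(0)|)$ locally uniformly. Finally $\zeta(0)=E(0)^{-1}\xi_L+o(|\xi_L|)$.
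\end{proof}

\subsection{The divergence along a leaf}

\begin{prop}\label{conn}
For almost every leaf, the Levi-Civita connections of $\omega_0$ and $\omega_1$ on $\g^*TX$ are the boundary values of one holomorphic connection, which is continuous on $\bar\Sigma$.
\end{prop}
\begin{proof}
Let $\hat\Lambda_i\subset\cJ$ be the graph of the data $(\eta,B)$ of $u_i$. Since $\Lambda_i$ is totally real, the lift $T\Lambda_i\to T\hat\Lambda_i$ extends to a complex linear map $H(\tau):TW\to T\cJ$, for $\tau\in\d\Sigma$. We first show that $H$ extends holomorphically along the leaf.

Fix a large $\ell$. By \cite[Theorem 1.2]{F}, the graph of a map which is holomorphic in a smoothly bounded planar domain, and continuous on its closure, has a neighbourhood that is fibrewise biholomorphic to an open subset of a vector bundle. So over $\Sigma_\ell$ we have fibre coordinates $z$ on $W$ and $y$ on $\cJ$. They are holomorphic in $\tau$, continuous up to the boundary, and centred at $\tilde\g(\tau)$ and $\hat\g(\tau)$.

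Apply Lemma \ref{near} to $2n$ narrow cones around a real basis of $\C^n$. This gives leaves $\g_{L,j}$ and vectors $\xi_{L,j}$. By the compactness of the block, $\hat\g_{L,j}\to\hat\g$ on $\Sigma_\ell$. Let $Z_L$ and $Y_L$ be the holomorphic matrices with columns $z(\tilde\g_{L,j})/|\xi_{L,j}|$ and $y(\hat\g_{L,j})/|\xi_{L,j}|$.

By Proposition \ref{rigid}, $Z_L^{\pm1}$ are bounded on $\Sigma_\ell$. So $H_L=Y_LZ_L^{-1}$ is holomorphic, and $|H_L|\le Cr_L^{-2}$. On $\d\Sigma\cap\Sigma_\ell$, Taylor's formula gives $H_L=H+O(r_L)$.

Seen from $\Sigma_{\ell/2}$, the two short sides of $\Sigma_\ell$ have harmonic measure less than $1/10$. By the two constants theorem, for large $L$,
$$|H_{L+1}-H_L|\le C\,r_L^{9/10}\,r_{L+1}^{-2/10}\le r_L^{1/2}\quad\text{on }\Sigma_{\ell/2}.$$
Thus $H_L$ converges uniformly there to an extension of $H$. The extensions for different $\ell$ agree, and they are right inverses of $T\cJ\to TW$, by the identity theorem.

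Restricted to vertical vectors, $H$ assigns to each covector at $\g(\tau)$ a holomorphic $2$-jet having that differential. Such a splitting is the same as a set of Christoffel symbols, $\delta B_{jk}=\Gamma_{jk}^l\,\delta\eta_l$. On $t=i$, the complexified tangent vectors of $\hat\Lambda_i$ with $\delta x=0$ satisfy
$$\delta\eta_l=G_{l\bar m}\,\delta\bar x^m,\qquad\delta B_{jk}=\d_jG_{k\bar m}\,\delta\bar x^m .$$
So there the $\Gamma_{jk}^l$ are the Christoffel symbols of $\omega_i$.
\end{proof}

For $i=0,1$ define $\ell_i(\tau)=\log(\rho_t/\rho_i)(\g(\tau))$. Near $t=i$ this function is smooth, and it vanishes on $t=i$.

\begin{lemma}\label{div}
For almost every leaf there is a real number $a$ such that $\d_t\ell_0=a$ on $t=0$ and $\d_t\ell_1=a$ on $t=1$.
\end{lemma}
\begin{proof}
Let $\nabla$ be the connection of Proposition \ref{conn}, and put $a(\tau)=-2\tr(E^{-1}\nabla_\tau E)$. This function is holomorphic on $\Sigma$ and continuous on $\bar\Sigma$. Since $\det G=|\det E|^{-2}$, on $t=i$ we have $a=2\d_\tau\ell_i=\d_t\ell_i$, which is real.

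By reflection, $a$ extends to $\C/2\Z$, say $a=\sum c_ke^{-i\pi k\tau}$. Translating the leaf by $is$ multiplies $c_k$ by $e^{\pi ks}$, but preserves its law. Hence $c_k=0$ for $k\ne0$.
\end{proof}

\subsection{Absence of tearing}
The next lemma is the only place where (T3) is used.

\begin{lemma}\label{L1}
As $t\to0$, $\ell_0(t)/t\to a$ in $L^1(\bP)$. Moreover $\bE\,a=0$.
\end{lemma}
\begin{proof}
Write $\log\rho_0=\psi_1-\psi_2$, with $\psi_j$ being $A\omega$-psh. By Proposition \ref{flat},
$$dd^c\ell_0=\g^*\big(\Ric\omega-dd^c\psi_1+dd^c\psi_2\big).$$
The positive measure $\g^*(A\omega+dd^c\psi_j)$ has expectation $dd^c\big(A\,\cE^\omega(\vp_t)+\int\psi_j\,d\mu_t\big)$. By (\ref{lip}), $|dd^c\ell_0|$ therefore has finite expected mass on $(0,1)\times[0,1]$.

By Lemma \ref{UI}, $\ell_0(t)$ converges in $L^1(\bP)$ at both ends, with limit $0$ at $t=0$. So $\ell_0$ is the sum of the Poisson integral of its values on $t=1$ and the Green potential of its Laplacian. Indeed, the difference is harmonic, and our maximum principle applies to it with both signs.

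Divide the Poisson and Green kernels by $t$. For each fixed value $t'$ of the real part of the second variable, they converge in $L^1(ds')$ as $t\to0$, and their norms are bounded independently of $t$ and $t'$. By stationarity and dominated convergence, $\ell_0(t)/t$ converges in $L^1(\bP)$. The limit is $a$.

Now $\bE\,\ell_0(t)=\int\log(\rho_t/\rho_0)\,d\mu_t\ge0$, so $\bE\,a\ge0$. The same argument at the other end gives $\ell_1(1-t)/t\to-a$ in $L^1(\bP)$. Hence $\bE\,a\le0$.
\end{proof}

Put $h_t=(\vp_t-\vp_0)/t$, and let $h$ be its bounded limit as $t\to0$. Below, the Laplacian $\Delta_0$ and the gradient are those of $\omega_0$ on $X-Z$. Define $\vv=-\frac12\nabla^{1,0}h$.

\begin{lemma}\label{vel}
We have $\Delta_0h\in L^1(\mu_0)$. Almost surely, $\g'(0)=\vv(\g(0))$.
\end{lemma}
\begin{proof}
Put $x=\rho_t/\rho_0$. Lemma \ref{L1} says that
\begin{equation}\label{ot}
\int_X(x\log x-x+1)\,d\mu_0=o(t).
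\end{equation}
In particular $\mu_0(x<1/2)=o(t)$. Where $x\ge1/2$ we have $|x-1|\le2x|\log x|$. For any Borel set $S\subset X$,
$$\int_Sx|\log x|\,d\mu_0=\bE\big[1_S(\g(t))\,|\ell_0(t)|\big].$$
By Lemmas \ref{UI} and \ref{L1}, $(x-1)/t$ is thus uniformly integrable for $\mu_0$ as $t\to0$. The same holds for $k_t=n(x^{1/n}-1)/t$. Also $\int k_t\,d\mu_0\to0$, by (\ref{ot}) and the inequality $0\le x-1-n(x^{1/n}-1)\le C(x\log x-x+1)$.

The measure $n\,dd^ch_t\wedge\omega_0^{n-1}$ has total mass zero, and it dominates $k_t\mu_0$. So the two differ by $o(1)$ in total variation. The Dunford--Pettis theorem gives $\Delta_0h\in L^1(\mu_0)$. Moreover $h_t\to h$ in $W^{1,1}_{loc}(X-Z)$.

It follows that $\d h_t(\g(t))\to\d h(\g(0))$ in probability. On the other hand, by (\ref{eta}),
$$\d h_t(\g(t))=\frac{\eta(t)-\d u_0(\g(t))}{t}\longrightarrow(B\g'-G\bar\g')-(B\g'+G\bar\g')=-2G\bar\g',$$
evaluated at $\tau=0$. This is the second assertion.
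\end{proof}

\begin{proof}[Proof of Theorem \ref{tame}]
Work in a small ball in $X-Z$, and let $\mathcal N$ be the maximal function of Lemma \ref{CZ} for $h$. Since $\Delta_0h$ is integrable, $\lambda\,|\{\mathcal N>\lambda\}|\to0$ as $\lambda\to\infty$. The restriction of $\vv$ to $\{\mathcal N\le\lambda\}$ extends to a field $\vv_\lambda$ of Lipschitz norm at most $C\lambda$. Then $\vv_\lambda\to\vv$ in $L^1$.

We claim that $\bar\d\vv_\lambda=0$ almost everywhere on $\{\mathcal N\le\lambda\}$. Let $\cK'$ consist of the leaves of a block which start in this set and satisfy $\g'(0)=\vv(\g(0))$. Take $\g$ and $\g_L$ as in Lemma \ref{near}.

Near $\tau=0$, the difference $\tilde\g_L-\tilde\g$ is holomorphic. By the mean value formula, its boundary values lie in a family of totally real subspaces which converges smoothly to $T\Lambda_0$. The Schauder estimate for this linear boundary problem bounds its $C^2$ norm by its sup norm on a larger half disc. So the expansion in Proposition \ref{rigid} may be differentiated:
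$$\vv_\lambda(\g(0)+\xi_L)-\vv_\lambda(\g(0))=E'(0)E(0)^{-1}\xi_L+o(|\xi_L|).$$
Use this for a countable family of arbitrarily narrow cones. We see that the differential of $\vv_\lambda$ at $\g(0)$, where it exists, is the complex linear map $E'(0)E(0)^{-1}$. Since $\mu_0\ge c\,\omega^n$, the claim follows.

Consequently $\|\bar\d\vv_\lambda\|_{L^1}\le C\lambda\,|\{\mathcal N>\lambda\}|\to0$, and $\vv$ is holomorphic on $X-Z$.

Take cut-off functions of the form $\phi(\psi_Z/j)$, which vanish near $Z$, tend to $1$, and have bounded Dirichlet energy for $\omega_0$. Since $h$ is bounded and $\Delta_0h\in L^1(\mu_0)$, integration by parts gives $\int|\nabla h|^2d\mu_0<\infty$. By (T1), $\vv$ is square integrable for $\omega$. Hence it extends holomorphically across $Z$.

By stationarity, $\g'=\vv(\g)$ on the line $t=0$, and therefore on all of $\bar\Sigma$. So $\g(\tau)=\Phi_\tau(\g(0))$, where $\Phi_\tau$ is the flow of $\vv$. Taking laws, we get $\mu_t=(\Phi_{t+is})_*\mu_0$. The currents $\omega_t$ and $(\Phi_{t+is})_*\omega_0$ lie in the same class, have bounded potentials, and have the same Monge--Amp\`ere measure. Hence they are equal.
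\end{proof}

\section{Appendix}

\subsection{Functions whose Laplacian is a measure}
The first lemma is standard Calder\'on--Zygmund theory.

\begin{lemma}\label{CZ}
Let $u\in L^1$ on a ball in $\R^m$, and suppose that its Laplacian for a smooth metric is a finite measure $\sigma$. On a smaller ball put
$$\mathcal N(x)=|\nabla u(x)|+\sup_{r<r_0}\frac1{r\,|B_r|}\int_{B(x,r)}|\nabla u-\nabla u(x)| .$$
Then $|\nabla u(x)-\nabla u(y)|\le C(\mathcal N(x)+\mathcal N(y))|x-y|$ for nearby points, and
$$\lambda\,|\{\mathcal N>\lambda\}|\le C(\|\sigma\|+\|u\|_{L^1}).$$
The left side tends to zero as $\lambda\to\infty$ if $\sigma\in L^1$.

If $u$ is psh, then at almost every $x$ there is a quadratic polynomial $T$ with $T(x)=u(x)$ such that $|\nabla u-\nabla T|$ has mean $o(r)$ on $B(x,r)$. Moreover, $u$ minus the affine part of $T$ is at most $C\mathcal N(x)r^2$ on $B(x,r/2)$.
\end{lemma}
\begin{proof}
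Up to a smooth term, $\nabla u$ is the integral of $\sigma$ against the gradient of the Green function. Split this integral at distance $2r$ from $x$. This bounds the supremum in $\mathcal N$ by the Hardy--Littlewood maximal function of $\sigma$ plus a maximal singular integral of $\sigma$. Both are of weak type $(1,1)$. The statement for $\sigma\in L^1$ follows by approximation with smooth functions, and the two point estimate follows by comparing means over two balls.

The existence of $T$ holds for any function whose Euclidean Laplacian is a measure \cite{APR}. The last bound follows from the Poincar\'e and submean inequalities.
\end{proof}

\subsection{Blowing up along a disc}

\begin{lemma}\label{blow}
Let $w(\tau,\xi)$ be psh on the product of a disc and a ball, with $w(\tau,0)=0$, and let $d\in\{1,2\}$. Suppose that for almost every $\tau$ we have $w(\tau,\xi)\le M(\tau)|\xi|^d$, and $r^{-d}w(\tau,r\,\cdot)\to Q(\tau,\cdot)$ in $L^1_{loc}$ as $r\to0$. If $M\ge1$ and $\log M\in L^1$, then $Q$ agrees almost everywhere with a psh function.
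\end{lemma}
\begin{proof}
Let $R_r(\tau)$ be the radius of the largest ball about $0$ in the fibre of the pseudoconvex open set $\{w<r^d\}$. Then $\log(r/R_r)$ is subharmonic, and it is at most $d^{-1}\log M$ almost everywhere. So it is locally bounded above, uniformly in small $r$. This means that $w\le C|\xi|^d$, locally uniformly in $\tau$. The rescaled functions are therefore relatively compact in $L^1_{loc}$, and any limit is psh and equals $Q$ almost everywhere.
\end{proof}

\begin{lemma}\label{det}
Let $H(\tau)$ be an almost everywhere positive Hermitian matrix function on a disc, such that $\xi^*H(\tau)\xi$ is psh. Then $\log\det H$ is subharmonic. If it is harmonic, there is a holomorphic invertible matrix $E$ with $E^*HE=I$.
\end{lemma}
\begin{proof}
Mollify in $\tau$ to obtain $H_\delta$ decreasing to $H$. Plurisubharmonicity says that $\d_{\bar\tau}(H_\delta^{-1}\d_\tau H_\delta)$ is semi-positive with respect to $H_\delta$. Its trace is $\d_\tau\d_{\bar\tau}\log\det H_\delta$, which proves the first assertion.

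In the harmonic case, $H^{\pm1}$ are locally bounded, and the traces tend to zero in $L^1_{loc}$. The entries of $H$ are linear combinations of subharmonic functions, so they lie in $W^{1,1}_{loc}$. Passing to the limit, $H^{-1}\d_\tau H$ is holomorphic. Solve $E'=-(H^{-1}\d_\tau H)E$. Then $E^*HE$ is Hermitian and is killed by $\d_\tau$. So it is constant, and we normalize it to be $I$.
\end{proof}

\subsection{Almost real maps on long cylinders}
The last proof uses the selection of a good radius, as in Wiman--Valiron theory. See \cite{NPS} for related results on the argument of a holomorphic function.

\begin{lemma}\label{cyl}
Let $\zeta_L$ be holomorphic maps from $\{|s|\le L\}\subset\C/2\Z$ to $\C^m$, with $|\zeta_L|\le1$ and $|\zeta_L(0)|\ge\exp(-L^A)$. Suppose that $|\im\zeta_L|\le\ep_L|\zeta_L|$ outside a set of area $L/100$, where $\ep_L\to0$. Then $\zeta_L=\zeta_L(0)+o(|\zeta_L(0)|)$ locally uniformly as $L\to\infty$.
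\end{lemma}
\begin{proof}
The function $H(s)=\log\max_t|\zeta_L|$ is convex, with $H\le0$ and $H(0)\ge-L^A$. So $H'\le3L^A$ for $s\le L/2$. We claim that $H'(L/4)<1$ for large $L$.

Suppose not, along a subsequence. Then $\log H'$ increases by only $O(\log L)$ over $[L/4,L/2]$. By averaging, there is $s_L$ in this interval such that
$$H'(s_L+\sqrt L)/H'(s_L-\sqrt L)\to1,$$
and such that the exceptional set has area at most $1/10$ in the band $|s-s_L|\le1/2$. Translate $s_L$ to $0$, and put $N_L=H'(0)\ge1$.

The subharmonic functions $\psi_L=(\log|\zeta_L|-H(0))/N_L$ satisfy $\max_t\psi_L\to s$ locally uniformly. By Hartogs' lemma, any limit is at most $s$, and equals $s$ at some point. By the maximum principle, $\psi_L\to s$ in $L^1_{loc}$.

Let $F=\zeta_L\cdot\zeta_L$, with the complex bilinear product, and put $\tilde\psi_L=(\frac12\log|F|-H(0))/N_L$. Then $\tilde\psi_L\le\psi_L$. Off the exceptional set we have $F=(1+o(1))|\zeta_L|^2$, so $\tilde\psi_L=\psi_L+o(1)$ there. The maximum principle again gives $\tilde\psi_L\to s$. As these functions are subharmonic, $\d_s\tilde\psi_L\to1$ in $L^1_{loc}$.

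Let $\vartheta=\arg F$, so that $\d_t\vartheta=-2N_L\,\d_s\tilde\psi_L$. On each circle $s=\text{const}$ without zeros of $F$, we have $\int\cos\vartheta\,\d_t\vartheta\,dt=0$. Hence the integral of $\cos\vartheta$ over the band tends to zero. But the band has area $2$, and $\cos\vartheta\to1$ outside a subset of area $1/10$. This contradiction proves the claim.

By symmetry $H'(-L/4)>-1$, in the original coordinate. So $H(\pm L/4)\le H(0)+L/4$. The coefficient of $e^{-i\pi k\tau}$ in $\zeta_L$ is therefore at most $\exp\big(H(0)+(1-\pi|k|)L/4\big)$. Summing over $k\ne0$ proves the lemma.
\end{proof}

\end{document}
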